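\documentclass[a4paper,10pt]{article}

\usepackage[english]{babel}
\usepackage{amsmath,amsfonts,amsthm,amssymb}
\usepackage{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Ha}{\mathcal{H}^2}
\newcommand{\supp}{\operatorname{spt}}
\newcommand{\inte}{\operatorname{int}}
\newcommand{\dive}{\operatorname{div}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title{Lower bounds for the Willmore energy of knotted surfaces.}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that every knotted closed surface in $\R^3$ has Willmore energy greater than $10\pi$.
For knotted tori other than those of trefoil type the bound is $11.29\pi$.
Hence the bound $8\pi$ of Langevin and Rosenberg is not optimal, although the total curvature estimate behind it is.
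Our main result on domains involves only the negative part of the mean curvature:
if its energy is below $6\pi$, then the fundamental group is free. This fails for every constant above $2\pi^2$.
The proof constructs a soap film inside the domain, which has the boundary as an obstacle and covers it at most once.
The topology forces the film to be singular, and the Li--Yau inequality is applied at a singular point.
\end{abstract}
\textbf{Keywords.} Willmore energy, knotted surfaces, handlebodies, soap films, Li--Yau inequality\\
\textbf{MSC.} 53A05, 53C42, 49Q05, 49Q20, 57K10

\section{Introduction}
\label{sec:1}

We study how the knotting of a closed connected smoothly embedded surface $\Sigma\subset\R^3$ is reflected in its Willmore energy
\begin{equation}
\label{eq:1_1}
 W(\Sigma):=\frac14\int_\Sigma H^2\,d\Ha .
\end{equation}
Here $H=\kappa_1+\kappa_2$ is the sum of the principal curvatures.
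The surface divides $S^3=\R^3\cup\{\infty\}$ into two compact manifolds, which we call its \emph{sides}.
It is \emph{unknotted} if both sides are handlebodies (balls included), and \emph{knotted} otherwise.
By Waldhausen \cite{Waldhausen} the unknotted surfaces of a given genus form a single isotopy class in $S^3$.
A torus always has a solid torus as one of its sides, and its \emph{knot type} is that of the core curve.

The energy \eqref{eq:1_1} is M\"obius invariant, and Willmore \cite{Willmore} showed that it is at least $4\pi$.
If only the genus is prescribed, minimisers exist by Simon \cite{Simon} and Bauer and Kuwert \cite{BauerKuwert}, and their energy is below $8\pi$, see \cite{Kusner}.
Marques and Neves \cite{MarquesNeves} proved that the minimum for tori is $2\pi^2$.
Recent preprints extend this to arbitrary codimension \cite{NiWang} and identify the minimisers of large genus with Lawson surfaces \cite{HellerHeller}.

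Much less is known if the surface is required to be knotted.
In analogy to the F\'ary--Milnor theorem for curves, Langevin and Rosenberg \cite{LangevinRosenberg} proved in 1976 that a knotted torus satisfies
\begin{equation}
\label{eq:1_2}
 W(\Sigma)\geq\int_\Sigma\max\{\kappa_1\kappa_2,0\}\,d\Ha\geq 8\pi ,
\end{equation}
see also the survey \cite{MarquesNevesSurvey}.
The same holds in every genus, see \cite{Morton} and \cite{KuiperMeeks84}.
For a knot type of bridge number $b$, Kuiper and Meeks \cite{KuiperMeeks87} showed that the infimum of the integral in \eqref{eq:1_2} is exactly $4\pi b$.
So the second inequality is optimal for every two-bridge knot.
The inequality of Li and Yau \cite{LiYau}, applied to a surface which almost touches itself, also stops at $8\pi$.
To our knowledge it has remained open whether knotted surfaces can have Willmore energy close to $8\pi$.
Our first result shows that they cannot, regardless of the genus.

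\begin{theorem}
\label{1_1}
Let $\Sigma\subset\R^3$ be a closed connected smoothly embedded surface.
\begin{enumerate}
\item[(i)] If $\Sigma$ is knotted, then $W(\Sigma)>10\pi$.
\item[(ii)] If neither side of $\Sigma$ is a handlebody, then $W(\Sigma)\geq16\pi$.
\item[(iii)] If $\Sigma$ is a knotted torus whose knot type is not a trefoil, then
\begin{equation*}
 W(\Sigma)>4\pi+12\arccos\left(-\tfrac13\right)>11.29\,\pi .
\end{equation*}
\end{enumerate}
\end{theorem}

The theorem rests on an estimate which treats each side separately.
By a \emph{domain} we mean a compact connected three dimensional submanifold $\Omega\subset\R^3$ with smooth boundary.
We denote its outer unit normal by $\nu$ and put $H=\dive_{\partial\Omega}\nu$, so that $H>0$ for a ball.
With $H_\pm:=\max\{\pm H,0\}$ we define
\begin{equation}
\label{eq:1_3}
 W_-(\Omega):=\frac14\int_{\partial\Omega}H_-^2\,d\Ha .
\end{equation}
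If this vanishes, then $\Omega$ is mean convex and hence a handlebody, see Lawson \cite{Lawson} and Meeks, Simon and Yau \cite{MeeksSimonYau}.
Our second result is an integral version of this fact.

\begin{theorem}
\label{1_2}
Let $\Omega\subset\R^3$ be a domain with $W_-(\Omega)<6\pi$.
If $\partial\Omega$ is connected, then $\Omega$ is a handlebody. Otherwise $\Omega$ is a connected sum of two handlebodies.
In particular $\pi_1(\Omega)$ is free.
\end{theorem}

The constant $6\pi\approx18.85$ is within five percent of the best possible one.
Indeed, thin tubular neighbourhoods of a stereographic image of the Clifford torus have fundamental group $\Z^2$, and for them $W_-$ tends to $2\pi^2\approx19.74$.
We do not determine the optimal constants in either theorem, see Remark \ref{5_2}.

The argument has two parts.
First we translate knottedness into a finite covering of $\Omega$, which has a section over $\partial\Omega$ but none over $\Omega$.
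Every extension of this section has to jump somewhere, and we minimise the area of the jump set.
Modelling soap films on covering spaces is an idea of Brakke \cite{Brakke}.
We use a $BV$ formulation as in \cite{AmatoBellettiniPaolini}, see also \cite{Choe} and \cite{Tissot} for fundamental domains of least perimeter.
By Taylor's theorem \cite{Taylor} the minimiser obeys Plateau's laws.
Unless it contains a closed surface of positive genus, the topology forces a triple line. For two-bridge knots other than the trefoil it forces a tetrahedral point.
The Li--Yau inequality then bounds the energy of the film from below by $6\pi$ and $12\arccos(-\frac13)$, respectively.
The role of $6\pi$ as the energy threshold for triple lines appears in the work of Rupp and Scharrer \cite{RuppScharrer}.

In the second part we bound the energy of the film from above by $W_-(\Omega)$.
For this we weight the area in a thin layer along $\partial\Omega$, just enough to make the boundary a barrier.
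The film is minimal outside of the layer.
A local comparison shows that inside the layer it covers $\partial\Omega$ asymptotically at most once.
This is the reason for allowing singularities: a least area surface in an isotopy class may lie on the obstacle with several sheets.

Section \ref{sec:2} provides the coverings.
In section \ref{sec:3} we construct the film for a given weight, and in section \ref{sec:4} we choose the weight and estimate the energy.
Both theorems are proved in section \ref{sec:5}.
Appendix \ref{sec:A} contains the statements of the main results which we quote.

\section{Marked coverings}
\label{sec:2}

Let $M$ be a compact connected $3$-manifold with boundary.
A \emph{marked covering} of $M$ is a finite covering $P:\tilde M\to M$, not necessarily connected, together with a continuous section $s_0:\partial M\to\tilde M$.
For a compact set $K\subset\inte M$ we say that $s_0$ \emph{extends to} $M\setminus K$ if it is the restriction of a continuous section over $M\setminus K$.

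The next lemma combines the criterion for handlebodies used in \cite{Lawson} with a doubling argument of Long and Niblo \cite{LongNiblo}.

\begin{lemma}[cf. \cite{Lawson}, \cite{LongNiblo}]
\label{2_1}
Let $M\subset S^3$ be a side of a closed connected surface. If $M$ is not a handlebody, then it has a marked covering for which $s_0$ does not extend to $M$.
\end{lemma}
\begin{proof}
Let $G=\pi_1(M)$ and let $G_\partial\subset G$ be the image of $\pi_1(\partial M)$. We first show $G_\partial\neq G$.

Cut $M$ along disjoint discs until no piece has a compressible boundary.
Every piece is again a side of a connected surface in $S^3$.
Pieces bounded by spheres are balls by Alexander's theorem.
Since $M$ is not a handlebody, some piece $M_1$ has an incompressible boundary of genus $\gamma\geq1$.
The discs along which $M_1$ is attached to the rest of $M$ lie in one larger disc in $\partial M_1$.
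Mapping the rest of $M$ into this disc, we obtain a retraction $M\to M_1$ which sends $\partial M$ into $\partial M_1$.
If $G_\partial=G$, then $\pi_1(\partial M_1)\to\pi_1(M_1)$ would therefore be onto.
It is also injective by the loop theorem.
This is impossible, because the first Betti numbers of $\partial M_1$ and $M_1$ are $2\gamma$ and $\gamma$.

The double of $M$ is a closed $3$-manifold, whose fundamental group is the amalgamated product $G*_{G_\partial}G$.
Let $\iota_1,\iota_2$ be the inclusions of the two factors and pick $\alpha\in G\setminus G_\partial$.
Then $\iota_1(\alpha)\neq\iota_2(\alpha)$, so Theorem \ref{A_5} gives a homomorphism $\varrho$ to a finite group with $\varrho(\iota_1(\alpha))\neq\varrho(\iota_2(\alpha))$.
The subgroup
\begin{equation*}
 G_0:=\{\beta\in G:\ \varrho(\iota_1(\beta))=\varrho(\iota_2(\beta))\}
\end{equation*}
has finite index and satisfies $G_\partial\subset G_0\neq G$.
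Hence the associated covering has a section over $\partial M$, but no section over $M$.
\end{proof}

\begin{lemma}
\label{2_2}
Let $M\subset S^3$ be a side of a closed connected surface, and let a marked covering of $M$ be given.
If $K\subset\inte M$ is a smoothly embedded sphere and $s_0$ extends to $M\setminus K$, then $s_0$ extends to $M$.
\end{lemma}
\begin{proof}
The other side of $\partial M$ is connected and disjoint from $K$. So one of the two balls in $S^3$ bounded by $K$ lies in $\inte M$.
Let $B\subset\inte M$ be a slightly larger ball.
The covering is trivial over $B$, and the given section maps the connected set $\partial B$ into one sheet. We continue it by this sheet.
\end{proof}

For two-bridge knots we can choose a covering which requires four different values to meet.
The degree argument below is a variant of Dold's proof of the Borsuk--Ulam theorem \cite{Dold}.

\begin{lemma}
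\label{2_3}
Let $M$ be diffeomorphic to the exterior of a nontrivial two-bridge knot other than a trefoil. Then $M$ has a marked covering with the following property.
If $K\subset\inte M$ is compact with empty interior and $s_0$ extends to $M\setminus K$, then there is an $x\in K$ such that $U\setminus K$ has at least four components for all sufficiently small open neighbourhoods $U$ of $x$.
\end{lemma}
\begin{proof}
We use Schubert's classical description of two-bridge knots, see \cite[Chapter 12]{BurdeZieschang}.
The double branched cover of the knot is a lens space $L(p,q)$ with $p$ odd. The value $p=1$ belongs to the trivial knot and $p=3$ to the trefoils, so $p\geq5$.
Let $\zeta=e^{2\pi i/p}$ and let $D$ be the dihedral group of order $2p$ acting on the unit sphere $S\subset\C^2$, generated by
\begin{equation*}
 g(z,w)=(\zeta z,\zeta^qw),\qquad \tau(z,w)=(\bar z,\bar w).
\end{equation*}
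Then $S/D$ is a $3$-sphere and the knot is the image of the fixed circles of the $p$ involutions $g^j\tau$.
These circles are pairwise disjoint, since $\langle g\rangle$ acts freely.
Hence $M=\hat M/D$, where $\hat M$ is the complement of invariant disjoint open tubes around the circles.

Let $I\subset D$ be the set of involutions, on which $D$ acts by conjugation, and put $\tilde M:=(\hat M\times I)/D$.
Continuous sections of $\tilde M\to M$ correspond to locally constant equivariant maps from $\hat M$ to $I$.
Assigning to each tube the involution which fixes its core defines $s_0$.
As $p$ is odd, $g$ permutes $I$ cyclically. We identify $I$ with $\Z_p$ in such a way that $g$ acts by $j\mapsto j+1$.

Now let $K$ be as in the statement and let $\hat K\subset S$ be its preimage.
An extension of $s_0$ yields a locally constant map $\lambda:S\setminus\hat K\to\Z_p$ with $\lambda\circ g=\lambda+1$, which is constant on each tube.
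The closures $C_j$ of the sets $\lambda^{-1}(j)$ cover $S$.
A point lying in four of them belongs to $\hat K$, and its image $x\in K$ has the required property.

Assume that there is no such point.
By compactness there is a $\delta>0$ such that at most three of the functions $f_j:=\max\{\delta-\operatorname{dist}(\cdot,C_j),0\}$ are positive at any point.
Hence $f:=(f_j/\sum_if_i)_{j\in\Z_p}$ is a $\Z_p$-equivariant map from $S$ to the $2$-skeleton $Q$ of the simplex with vertex set $\Z_p$.

Let $c:=\gcd(p,3)$ and let $S'$ be the unit sphere in $\C^2$, on which the generator of $\Z_p$ acts by $(z,w)\mapsto(\zeta z,\zeta^cw)$.
The stabiliser of a point of $Q$ permutes the at most three vertices of the smallest face containing it freely, and it has odd order.
So it is trivial, unless $c=3$ and the point is the barycentre of a triangle $\{j,j+\frac p3,j+\frac{2p}3\}$.
In that case it is the subgroup of order $3$, which fixes $(0,1)\in S'$.
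Thus there is an equivariant map from the vertices of the barycentric subdivision of $Q$ to $S'$.
The edges and triangles of this subdivision are permuted freely and $S'$ is simply connected, so the map extends to an equivariant map $Q\to S'$.
Its composition with $f$ is an equivariant map $S\to S'$ of degree zero, because $Q$ is two dimensional.

On the other hand, choose $m\geq1$ with $mq\equiv c\pmod p$.
Then $(z,w)\mapsto(z,w^m)/|(z,w^m)|$ is an equivariant map $S\to S'$ of degree $m$.
Since $\Z_p$ acts freely on $S$ and preserves both orientations, the degrees of any two equivariant maps are congruent modulo $p$, see \cite[Section II.4]{tomDieck}.
(After an equivariant homotopy the maps agree on a $2$-skeleton, and the $p$ cells in an orbit of $3$-cells contribute equally to the difference of the degrees.)
Hence $p$ divides $m$ and therefore $c\in\{1,3\}$, which contradicts $p\geq5$.
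\end{proof}

\section{Sections of least area}
\label{sec:3}

Let $\Omega\subset\R^3$ be a domain with a marked covering $(P,s_0)$, and write $\Sigma:=\partial\Omega$, which may be disconnected here.
Let $d$ be the signed distance to $\Sigma$, positive inside $\Omega$, so that $\nabla d=-\nu$ and $\Delta d=-H$ on $\Sigma$.
We fix $\rho>0$ such that $d$ and the nearest point projection $\Pi$ onto $\Sigma$ are smooth on $\{|d|<2\rho\}$, and we set $\Omega^+:=\{d>-\rho\}$.
The covering extends to $\Omega^+$ and $s_0$ extends continuously to the collar $\{|d|<\rho\}$.
We lift the euclidean metric to the covering space.

A measurable section $s$ over $\Omega^+$ is called \emph{admissible} if $s=s_0$ on $\Omega^+\setminus\Omega$ and its image $E$ has finite perimeter in the covering space.
Over a ball $B\subset\Omega^+$ we number the sheets and let $E_i\subset B$ be the set on which $s$ takes values in the $i$-th sheet.
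The $E_i$ form a Caccioppoli partition, and the \emph{jump set} $J_s$ is given in $B$ by the union of their reduced boundaries.
Almost every point of $J_s$ lies in exactly two of these, see \cite[Theorem 4.17]{AFP}.
For $\varphi\in C^\infty(\overline{\Omega^+})$ we therefore have
\begin{equation}
\label{eq:3_1}
 \mathcal{A}_\varphi(s):=\int_{J_s}e^{2\varphi}\,d\Ha=\frac12\int_{\partial^*E}e^{2\varphi\circ P}\,d\Ha .
\end{equation}
Admissible sections exist, since we may triangulate $\Omega$ and choose a sheet over each simplex.
The right hand side of \eqref{eq:3_1} is lower-semicontinuous under $L^1$-convergence of $E$, and this convergence preserves the property of meeting almost every fibre exactly once.
By $BV$-compactness $\mathcal{A}_\varphi$ has a minimiser $s$ among the admissible sections. We set
\begin{equation}
\label{eq:3_2}
 \mu:=\Ha\lfloor J_s,\qquad K:=\supp\mu\subset\Omega .
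\end{equation}
Then $\mu$ is an integral varifold of multiplicity one, possibly zero.
In the next two lemmas we assume that $\Sigma$ is a strict barrier, i.e.
\begin{equation}
\label{eq:3_3}
 H+2\partial_\nu\varphi>0\quad\mbox{on }\Sigma .
\end{equation}

\begin{lemma}
\label{3_1}
We have $K\subset\inte\Omega$ and $\mu=\Ha\lfloor K$, and $s$ agrees almost everywhere with an extension of $s_0$ to $\Omega\setminus K$.
The generalised mean curvature vector of $\mu$ in $\R^3$ is
\begin{equation}
\label{eq:3_4}
 \vec H_\mu=2\nabla^\perp\varphi .
\end{equation}
\end{lemma}
\begin{proof}
Let $X\in C_c^\infty(\Omega^+,\R^3)$ satisfy $\langle X,\nu\rangle\leq0$ on $\Sigma$. Its flow $\Phi_t$ maps $\Omega$ into itself for $t\geq0$.
The lifted flow carries $s$ to a section with jump set $\Phi_t(J_s)$.
This section is admissible, because backward trajectories starting outside of $\Omega$ stay outside, where their lifts follow $s_0$.
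Minimality yields
\begin{equation}
\label{eq:3_5}
 \int e^{2\varphi}\left(\dive_\mu X+2\langle\nabla\varphi,X\rangle\right)d\mu\geq0 .
\end{equation}

To show that $K$ avoids $\Sigma$ we use the usual test field for the maximum principle, cf. \cite{SolomonWhite}.
By \eqref{eq:3_3} there are $c_0>0$ and $t_0\in(0,\rho)$ with $\Delta d+2\langle\nabla\varphi,\nabla d\rangle\leq-c_0$ on $\{0\leq d\leq t_0\}$.
Let $n$ be a unit normal of the approximate tangent plane of $\mu$ and let $\nabla^T$ denote the tangential gradient.
Since $D^2d(\nabla d,\cdot)=0$, we have on this set
\begin{equation*}
 |D^2d(n,n)|\leq C_0\left(1-\langle n,\nabla d\rangle^2\right)=C_0|\nabla^Td|^2 .
\end{equation*}
We decrease $t_0$ such that $t_0^{-2}\geq C_0$, and we put $\psi(t):=\exp(-1/(t_0-t))$ for $t<t_0$ and $\psi(t):=0$ otherwise.
Then $\psi'\leq-C_0\psi$ on $[0,\infty)$.
We choose $X=\psi(d)\nabla d$, cut off in $\{d<-\rho/2\}$. On $\Omega$ it satisfies
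\begin{align*}
 \dive_\mu X+2\langle\nabla\varphi,X\rangle
 &=\psi'(d)|\nabla^Td|^2+\psi(d)\left(\Delta d-D^2d(n,n)+2\langle\nabla\varphi,\nabla d\rangle\right)\\
 &\leq-c_0\psi(d).
\end{align*}
Hence \eqref{eq:3_5} gives $K\subset\{d\geq t_0\}$.

Consequently equality holds in \eqref{eq:3_5} for every smooth vector field on $\R^3$.
Inserting $e^{-2\varphi}X$ we obtain $\int\dive_\mu X\,d\mu=-\int\langle2\nabla^\perp\varphi,X\rangle\,d\mu$, which is \eqref{eq:3_4}.
By Theorem \ref{A_1} the density of $\mu$ is at least one on $K$.
Since it vanishes $\Ha$-almost everywhere outside of $J_s$, we get $\mu=\Ha\lfloor K$.

In a ball disjoint from $K$ all $E_i$ have perimeter zero, so one of them has full measure.
Thus $s$ has a continuous representative on $\Omega^+\setminus K$.
It equals $s_0$ outside of $\Omega$ and by continuity also on $\Sigma$.
\end{proof}

From now on $s$ denotes the continuous representative.
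That boundaries of minimal partitions are almost minimal sets goes back to Almgren \cite{Almgren}. In our setting a short degree argument suffices.

\begin{lemma}[cf. \cite{Almgren}, Chapter VI]
\label{3_2}
The set $K$ satisfies the hypothesis of Theorem \ref{A_2}. If all its points are planar, then it is a smooth closed surface, possibly empty or disconnected.
\end{lemma}
\begin{proof}
Let $f:\R^3\to\R^3$ be Lipschitz and $U:=\{x:f(x)\neq x\}$. We may assume that $U$ meets $K$.
If $r:=\operatorname{diam}(U\cup f(U))$ is small compared to $\operatorname{dist}(K,\Sigma)$, then $U\cup f(U)$ is compactly contained in an open ball $B\subset\subset\inte\Omega$.
The sets $E_i\subset B\setminus K$ are open and $\partial E_i\subset K\cup\partial B$.
Hence the Brouwer degrees
\begin{equation*}
 n_i(y):=\deg(f,E_i,y),\qquad y\in B\setminus f(K),
\end{equation*}
are well defined and locally constant, and $\sum_in_i(y)=\deg(f,B,y)=1$.
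We define $s'(y)$ to be the point over $y$ in the first sheet $i$ with $n_i(y)\neq0$.
Near $\partial B$ this agrees with $s$, and we put $s':=s$ outside of $B$.

The section $s'$ is continuous outside of the compact set $f(K)$, which has finite $\Ha$-measure.
So $s'$ is admissible with $J_{s'}\subset f(K)$, see \cite[Proposition 3.62]{AFP}.
Since $f(K)=(K\setminus U)\cup f(K\cap U)$, minimality gives
\begin{equation*}
 \int_{K\cap U}e^{2\varphi}\,d\Ha\leq\int_{f(K\cap U)}e^{2\varphi}\,d\Ha .
\end{equation*}
The oscillation of $\varphi$ on $U\cup f(U)$ is at most $Cr$, and \eqref{eq:A_2} follows.

Near a planar point $K$ is a $C^{1,\alpha}$-graph by Allard's theorem \cite[\S24]{SimonBook}.
It solves \eqref{eq:3_4} weakly and is therefore smooth by Schauder theory.
\end{proof}

\section{Boundary layer and energy estimate}
\label{sec:4}

We now choose the weight $\varphi$. The outcome is the following comparison of energies.

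\begin{lemma}
\label{4_1}
Let $\Omega\subset\R^3$ be a domain with a marked covering, and let $\Lambda>W_-(\Omega)$.
Then there is a compact set $K\subset\inte\Omega$ such that $s_0$ extends to $\Omega\setminus K$, the conclusions of Lemma \ref{3_2} hold, and $\mu=\Ha\lfloor K$ is an integral varifold with
\begin{equation}
\label{eq:4_1}
 \frac14\int|\vec H_\mu|^2\,d\mu<\Lambda .
\end{equation}
\end{lemma}
\begin{proof}
Choose $h\in C^\infty(\Sigma)$ with $h>H_-$ and $\frac14\int_\Sigma h^2\,d\Ha<\Lambda$.
Next choose a smooth triangulation of $\Sigma$ by closed triangles $A_1,\dots,A_N$, which is so fine that $h_j:=\max_{A_j}h$ satisfies
\begin{equation}
\label{eq:4_2}
 \frac14\sum_{j=1}^Nh_j^2\,\Ha(A_j)<\Lambda .
\end{equation}
Below $C$ may depend on $\Omega$, $h$ and the triangulation, but not on $\varepsilon$.

Let $\eta\in C_c^\infty((-1,1))$ satisfy $0\leq\eta\leq1=\eta(0)$, and put $\chi(t):=\int_t^\infty\eta$.
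For $0<\varepsilon<\rho$ we define
\begin{equation}
\label{eq:4_3}
 \varphi_\varepsilon:=\frac\varepsilon2\,\chi\left(\frac d\varepsilon\right)h\circ\Pi\quad\mbox{on }\{-\rho\leq d\leq\varepsilon\},
 \qquad\varphi_\varepsilon:=0\quad\mbox{on }\{d\geq\varepsilon\}.
\end{equation}
This function is smooth and $|\varphi_\varepsilon|\leq C\varepsilon$. On $\{0\leq d\leq\varepsilon\}$ its gradient is
\begin{equation*}
 \nabla\varphi_\varepsilon=-\frac12\,\eta\left(\frac d\varepsilon\right)(h\circ\Pi)\nabla d+\frac\varepsilon2\,\chi\left(\frac d\varepsilon\right)\nabla(h\circ\Pi).
\end{equation*}
In particular $H+2\partial_\nu\varphi_\varepsilon=H+h>0$ on $\Sigma$, so \eqref{eq:3_3} holds.
Let $s_\varepsilon$ be a minimiser of $\mathcal{A}_{\varphi_\varepsilon}$, with $\mu_\varepsilon$ and $K_\varepsilon$ as in \eqref{eq:3_2}.
By Lemmas \ref{3_1} and \ref{3_2} it only remains to verify \eqref{eq:4_1} for small $\varepsilon$.

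The layer $\{0\leq d\leq\varepsilon\}$ is the union of the prisms
\begin{equation*}
 Z_j:=\{x:\ 0\leq d(x)\leq\varepsilon,\ \Pi(x)\in A_j\}.
\end{equation*}
By \eqref{eq:3_4} the mean curvature of $\mu_\varepsilon$ vanishes outside of the layer, and
\begin{equation}
\label{eq:4_4}
 |\vec H_{\mu_\varepsilon}|\leq h_j+C\varepsilon\quad\mu_\varepsilon\mbox{-a.e. in }Z_j .
\end{equation}

To estimate $\mu_\varepsilon(Z_j)$ we replace $s_\varepsilon$ by $s_0$ on $Z_j$.
This gives an admissible section $s'$.
It does not jump along the base $A_j$ of the prism, because it equals $s_0$ on both sides of it.
Up to a null set we therefore have
\begin{equation*}
 J_{s'}\subset(K_\varepsilon\setminus Z_j)\cup(\partial Z_j\setminus\Sigma).
\end{equation*}
The top of the prism has area at most $\Ha(A_j)+C\varepsilon$ and its lateral faces have area at most $C\varepsilon$.
Hence $\mathcal{A}_{\varphi_\varepsilon}(s_\varepsilon)\leq\mathcal{A}_{\varphi_\varepsilon}(s')$ and $|\varphi_\varepsilon|\leq C\varepsilon$ imply
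\begin{equation}
\label{eq:4_5}
 \mu_\varepsilon(Z_j)\leq e^{C\varepsilon}\,\Ha(\partial Z_j\setminus\Sigma)\leq\Ha(A_j)+C\varepsilon .
\end{equation}
Combining \eqref{eq:4_4} and \eqref{eq:4_5} we arrive at
\begin{equation*}
 \frac14\int|\vec H_{\mu_\varepsilon}|^2\,d\mu_\varepsilon\leq\frac14\sum_{j=1}^N(h_j+C\varepsilon)^2\left(\Ha(A_j)+C\varepsilon\right).
\end{equation*}
By \eqref{eq:4_2} this is less than $\Lambda$ if $\varepsilon$ is small enough.
\end{proof}

\section{Singular points and lower bounds}
\label{sec:5}

\begin{proof}[Proof of Theorem \ref{1_2}]
We apply Lemma \ref{4_1} with $\Lambda=6\pi$ to an arbitrary marked covering of $\Omega$.
By \eqref{eq:A_1} the density of $\mu$ is less than $\frac32$ everywhere.
So all points of $K$ are planar, and $K$ is a smooth closed surface with Willmore energy below $6\pi$.
Each component contributes at least $4\pi$, and by Theorem \ref{A_3} a component of positive genus contributes at least $2\pi^2>6\pi$.
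We have shown:
\begin{equation}
\label{eq:5_1}
 \begin{array}{c}\mbox{For every marked covering of $\Omega$ the section $s_0$ extends to $\Omega\setminus K$,}\\
 \mbox{where $K\subset\inte\Omega$ is empty or a smoothly embedded sphere.}\end{array}
\end{equation}
If $\partial\Omega$ is connected, Lemmas \ref{2_2} and \ref{2_1} show that $\Omega$ is a handlebody.

Now let $\partial\Omega$ be disconnected.
Every bounded component of $\R^3\setminus\Omega$ contributes at least $4\pi$ to $W_-(\Omega)$.
Indeed, where it touches the boundary of its convex hull we have $H\leq0$ and $\frac14H^2\geq\kappa_1\kappa_2\geq0$, and the Gauss map covers the unit sphere on this set.
Hence $S^3\setminus\inte\Omega$ has exactly two components $V_1$ and $V_2$, with connected boundaries $\Sigma_1$ and $\Sigma_2$.

We apply \eqref{eq:5_1} to the trivial two-sheeted covering, with $s_0$ lying in the $i$-th sheet over $\Sigma_i$.
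Then $K$ has to be a sphere separating $\Sigma_1$ from $\Sigma_2$. It bounds balls $B_i\supset V_i$ in $S^3$.
Thus $\Omega$ is the connected sum of $M_1:=\Omega\cup V_2$ and $M_2:=\Omega\cup V_1$.

Consider any marked covering of $M_1$.
It has a continuous section over the ball $B_2\subset\inte M_1$.
Using this section on $\Sigma_2$ we obtain a marked covering of $\Omega$, to which \eqref{eq:5_1} applies with some set $K'$.
The resulting section over $\Omega\setminus K'$ and the chosen section over $V_2$ agree on $\Sigma_2$. So $s_0$ extends to $M_1\setminus K'$.
By Lemmas \ref{2_2} and \ref{2_1} the manifold $M_1$ is a handlebody, and the same argument applies to $M_2$.
\end{proof}

\begin{lemma}
\label{5_1}
Let the domain $\Omega\subset\R^3$ be diffeomorphic to the exterior of a nontrivial two-bridge knot other than a trefoil. Then
\begin{equation*}
 W_-(\Omega)\geq12\arccos\left(-\tfrac13\right).
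\end{equation*}
\end{lemma}
\begin{proof}
We apply Lemma \ref{4_1} to the covering of Lemma \ref{2_3}, with any $\Lambda>W_-(\Omega)$.
The set $K$ has finite area and hence empty interior. Let $x\in K$ be the point given by Lemma \ref{2_3}.
Planar points and triple points have arbitrarily small neighbourhoods which are divided by $K$ into two or three components.
So $x$ is a tetrahedral point, and \eqref{eq:A_1} yields
\begin{equation*}
 12\arccos\left(-\tfrac13\right)=4\pi\,\theta^2(\mu,x)<\Lambda .\qedhere
\end{equation*}
\end{proof}

To pass from $W_-$ to $W$ we send a point of the surface to infinity.

\begin{proof}[Proof of Theorem \ref{1_1}]
Let $\Omega$ be the bounded side of $\Sigma$, with outer normal $\nu$, and let $\Omega'$ be the other side. For $y\in\R^3$ we put
\begin{equation}
\label{eq:5_2}
 H_y(x):=H(x)-4\,\frac{\langle x-y,\nu(x)\rangle}{|x-y|^2},\qquad x\in\Sigma\setminus\{y\}.
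\end{equation}
For $y\notin\Sigma$ let $\mathcal{I}_y$ be the inversion in the unit sphere about $y$.
It multiplies the area element of $\Sigma$ by $|x-y|^{-4}$.
The image of $\Sigma$ has mean curvature $|x-y|^2H_y$ with respect to the normal induced by $\nu$. Therefore
\begin{equation}
\label{eq:5_3}
\begin{aligned}
 W_-(\mathcal{I}_y(\Omega))&=\frac14\int_\Sigma(H_y)_-^2\,d\Ha&&\mbox{for }y\notin\Omega,\\
 W_-(\mathcal{I}_y(\Omega'))&=\frac14\int_\Sigma(H_y)_+^2\,d\Ha&&\mbox{for }y\in\inte\Omega .
\end{aligned}
\end{equation}

Choose $r>0$ such that $\Sigma$ has interior and exterior touching balls of radius $r$ at every point.
If $y\notin\Omega$, then $|y-x+r\nu(x)|\geq r$ for all $x\in\Sigma$, which means $H_y\geq H-\frac2r$.
In the same way $H_y\leq H+\frac2r$ for $y\in\Omega$.
So both integrands in \eqref{eq:5_3} are bounded independently of $y$.
We fix $x_0\in\Sigma$ and let $y\to x_0$ from the respective side.
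By dominated convergence the two integrals converge to
\begin{equation*}
 w_-:=\frac14\int_\Sigma(H_{x_0})_-^2\,d\Ha\qquad\mbox{and}\qquad w_+:=\frac14\int_\Sigma(H_{x_0})_+^2\,d\Ha .
\end{equation*}
Theorem \ref{1_2} now gives $w_-\geq6\pi$ if $\Omega$ is not a handlebody, and $w_+\geq6\pi$ if $\Omega'$ is not a handlebody.
If the side in question is as in Lemma \ref{5_1}, the bound improves to $12\arccos(-\frac13)$.

The vector field $X:=(x-x_0)/|x-x_0|^2$ satisfies $\dive_\Sigma X=2\langle X,\nu\rangle^2$.
The divergence theorem on $\Sigma\setminus B_\delta(x_0)$ yields for $\delta\to0$
\begin{equation*}
 \int_\Sigma\left(2\langle X,\nu\rangle^2-H\langle X,\nu\rangle\right)d\Ha=-2\pi .
\end{equation*}
Expanding the square of \eqref{eq:5_2} we obtain the well-known identity (cf. \cite[\S1]{Simon})
\begin{equation}
\label{eq:5_4}
 W(\Sigma)=4\pi+w_-+w_+ .
\end{equation}

A knotted surface is not a round sphere, so we can choose $x_0$ with $\kappa_1(x_0)\neq\kappa_2(x_0)$.
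As $x\to x_0$ along the $i$-th principal direction, $H_{x_0}(x)$ tends to $H(x_0)-2\kappa_i(x_0)$.
These two limits are nonzero and have opposite signs, hence $w_->0$ and $w_+>0$.
Together with \eqref{eq:5_4} this proves (i) and (ii), and it proves (iii) for knots of bridge number two.

If the bridge number is at least three, we may assume by M\"obius invariance that the solid torus is the bounded side.
Then Theorem \ref{A_4} gives $W(\Sigma)\geq12\pi$, which exceeds the bound in (iii).
\end{proof}

\begin{remark}
\label{5_2}
The trefoil has to be excluded in Lemma \ref{2_3}.
Its exterior is a regular neighbourhood of a M\"obius band whose boundary is wound three times around a circle.
This polyhedron has a triple line but no vertex, and every $s_0$ extends to its complement.
Moreover $\frac3\pi\arccos(-\frac13)$ is the largest density of a soap film, so the Li--Yau inequality at a single point cannot give more than Lemma \ref{5_1}.
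The infimum of $W$ among knotted surfaces remains unknown, and we do not expect it to be $10\pi$.
We also leave open whether the fundamental group of a domain is free whenever $W_-(\Omega)<2\pi^2$.
\end{remark}

\appendix
\section{Auxiliary Results}
\label{sec:A}

The first statement is the varifold version of the inequality of Li and Yau \cite{LiYau}. It follows from Simon's monotonicity formula \cite{Simon}.

\begin{theorem}[See \cite{KuwertSchaetzle}, Appendix A]
\label{A_1}
Let $\mu$ be an integral $2$-varifold in $\R^3$ with compact support and generalised mean curvature $\vec H_\mu\in L^2(\mu)$.
Then $\theta^2(\mu,x):=\lim_{r\to0}\mu(B_r(x))/(\pi r^2)$ exists for every $x$, it is at least $1$ on $\supp\mu$, and
\begin{equation}
\label{eq:A_1}
 4\pi\,\theta^2(\mu,x)\leq\frac14\int|\vec H_\mu|^2\,d\mu .
\end{equation}
\end{theorem}

The second one contains Plateau's laws.

\begin{theorem}[See \cite{Taylor}]
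\label{A_2}
Let $K\subset\R^3$ be compact and rectifiable with $\Ha(K)<\infty$ and $K=\supp(\Ha\lfloor K)$. Assume that there are $C,\delta>0$ such that
\begin{equation}
\label{eq:A_2}
 \Ha(K\cap U)\leq(1+Cr)\,\Ha(f(K\cap U))
\end{equation}
whenever $f:\R^3\to\R^3$ is Lipschitz, $U=\{x:f(x)\neq x\}$ and $r=\operatorname{diam}(U\cup f(U))<\delta$.
Then near each of its points $K$ is the image of its tangent cone under a local $C^1$-diffeomorphism of $\R^3$. This cone is one of the following:
\begin{enumerate}
\item[(i)] a plane, with density $1$ (planar point),
\item[(ii)] three half planes meeting at equal angles along a line, with density $\frac32$ (triple point),
\item[(iii)] the cone from the centre of a regular tetrahedron over its edges, with density $\frac3\pi\arccos(-\frac13)$ (tetrahedral point).
\end{enumerate}
\end{theorem}

We also need two known lower bounds for smooth surfaces.

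\begin{theorem}[See \cite{MarquesNeves}]
\label{A_3}
Every closed connected smoothly embedded surface $\Sigma\subset\R^3$ of positive genus satisfies $W(\Sigma)\geq2\pi^2$.
\end{theorem}

\begin{theorem}[See \cite{KuiperMeeks87}]
\label{A_4}
Let $\Sigma\subset\R^3$ bound a solid torus whose core has bridge number $b$.
Then $\int_\Sigma|\kappa_1\kappa_2|\,d\Ha\geq8\pi b$. By the Gauss--Bonnet theorem this implies $W(\Sigma)\geq4\pi b$.
\end{theorem}

The last result is due to Hempel, in combination with the geometrisation theorem.

\begin{theorem}[See \cite{Hempel}, \cite{AFW}]
\label{A_5}
The fundamental group of a closed $3$-manifold is residually finite, i.e. any two distinct elements have distinct images in some finite quotient.
\end{theorem}

\end{document}
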